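\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}

\title{Sampling Random Tilings in Nearly Linear Time\\ Through Nonintersecting Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give exact samplers for random lozenge tilings of the hexagon and random domino tilings of the Aztec diamond which use $n^2(\log n)^{O(1)}$ bit operations in expectation, where $n$ is the side length. This is optimal up to logarithmic factors. Shuffling takes order $n^3$ steps, and the fastest determinant algorithm takes $O(n^\omega)$ operations on large numbers, where $\omega$ is the exponent of matrix multiplication. The method also covers trapezoids with arbitrary dents and volume weights. We show that one step of the nonintersecting Bernoulli walk behind these tilings is the sign pattern of a discrete Hilbert transform of independent exponential variables. For the Aztec diamond, the dynamical loop equation bounds the cost of deciding these signs.
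\end{abstract}

\section{Introduction}

Lozenge and domino tilings of a planar domain are the perfect matchings of a piece of the honeycomb or the square lattice. They can be counted by a determinant \cite{Kas}. A uniformly random tiling of a large domain has a limit shape, often with frozen regions along the boundary \cite{JPS,CLP}; see \cite{Gor} for an account. Many of these phenomena were seen in computer samples before they were proved, and the problem of producing an exact sample has a long history of its own.

The hexagon and the Aztec diamond of side $n$ have order $n^2$ tiles and $e^{\Theta(n^2)}$ tilings, so any sampler needs order $n^2$ bit operations. For a square with one corner removed, this bound is attained up to logarithms by way of spanning trees \cite{Wil96,KPW}. To our knowledge it has been open whether it can be attained for the hexagon or the Aztec diamond, the two basic domains with frozen regions. We show that it can.

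Let $h=(h_1<\dots<h_k)$ be integers in $[0,W]$, where $W\geq2$. We write $y\prec h$ if $y$ consists of $k-1$ integers with $h_i<y_i\leq h_{i+1}$. A \emph{Gelfand--Tsetlin pattern} with top row $h$ is a sequence
\[
h^1\prec h^2\prec\dots\prec h^k=h .
\]
These patterns encode the lozenge tilings of a trapezoid with dents at $h$, and also the semistandard Young tableaux of a fixed shape with entries at most $k$. The top row $\{0,\dots,A-1\}\cup\{A+C,\dots,A+B+C-1\}$ gives the hexagon with sides $A,B,C$. In that case the sum of all entries is, up to an additive constant, the volume of the corresponding boxed plane partition \cite{CLP,Gor}.

Our algorithms run on a random access machine with fair random bits. We say that a positive rational number has \emph{size} at most $Q$ if its numerator and denominator are at most $Q$.

\begin{theorem}\label{t:lozenge}
Given $h$ and a rational $q>0$ of size at most $Q$, one can sample a Gelfand--Tsetlin pattern with top row $h$, with probability exactly proportional to $q^{\text{sum of its entries}}$. The expected number of bit operations is
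\[
k^2(\log W)^{O(1)}\quad\text{if }q=1,\qquad kW(\log (WQ))^{O(1)}\quad\text{in general}.
\]
In particular, a uniformly random lozenge tiling of a hexagon with sides at most $n$ can be sampled exactly with $n^2(\log n)^{O(1)}$ expected bit operations.
\end{theorem}

\begin{theorem}\label{t:domino}
Given $n\geq2$ and a rational $\alpha>0$ of size at most $Q$, one can sample a domino tiling of the Aztec diamond of order $n$, with probability exactly proportional to $\alpha^{\#\{\text{vertical dominoes}\}/2}$. The expected number of bit operations is $n^2(\log (nQ))^{O(1)}$.
\end{theorem}

The third result concerns domains glued from trapezoids along a line. They are defined in Section \ref{s:glue}, and include the hexagon with a hole and the nonconvex polygons of this type studied in \cite{BGG,BorGG}.

\begin{theorem}\label{t:glue}
A uniformly random tiling of a domain glued from a bounded number of trapezoids along a segment of length $n$ can be sampled exactly with $O(n^2)$ arithmetic operations on rational numbers, $O(n)$ comparisons with uniform random variables, and a further $n^2(\log n)^{O(1)}$ expected bit operations.
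\end{theorem}

In Theorem \ref{t:glue} we make no claim about the length of the rational numbers. Arbitrary polygons are not covered, and we have not optimized the logarithms.

Earlier samplers are of three kinds. Markov chains with local moves \cite{LRS} become exact through coupling from the past \cite{PW}, and use $O(n^4\log n)$ updates on the hexagon \cite{Wil04}. Bijective and shuffling algorithms build the tiling through a sequence of intermediate objects. Domino shuffling \cite{EKLP,JPS} takes order $n^3$ steps. For the hexagon, Krattenthaler \cite{Kra} obtained $O(n^4)$ and Borodin and Gorin \cite{BG} obtained $O(n^3)$; see \cite{BGR,BBB} for weighted models. Determinant algorithms apply to all planar graphs. Wilson's \cite{Wil97} uses $O(n^3)$ arithmetic operations, and Mucha and Sankowski \cite{MS} reduced this to $O(n^\omega)$. These operations act on numbers which may have order $n^2$ digits. For standard rather than semistandard tableaux, a fast sampler is provided by the hook walk \cite{GNW}.

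We now outline the proofs. As in Huang \cite{H}, a tiling is read row by row as a family of nonintersecting Bernoulli walks. Particles at $x_1<\dots<x_N$ jump by $e\in\{0,1\}^N$, with probability proportional to
\begin{equation}\label{e:step}
a_e=\frac{V(x+e)}{V(x)}\prod_{i=1}^N\phi^+(x_i)^{e_i}\phi^-(x_i)^{1-e_i}.
\end{equation}
Here $V$ is the Vandermonde determinant, and the zeros of $\phi^\pm$ mark the boundary of the domain. In \cite{H} the step is studied through the dynamical loop equation, a cancellation of residues which descends from \cite{BGG} and was extended in \cite{GH}. This equation has been used for limit theorems, most recently in \cite{HXX}. We use it to compute a normalizing constant and the mean number of jumps. To reach our bounds we must sample \eqref{e:step} in nearly linear time, although all pairs of particles interact.

Consider a ratio of characteristic polynomials of two consecutive rows. We choose the residues of such a ratio at random, and read off the next row from its zeros. For $\phi^+(z)=\fb-z$ and $\phi^-(z)=z-\fa$, the resulting rule is as follows. Put independent standard exponential variables $\xi_h$ on the empty sites $h$ of $\{\fa,\dots,\fb\}$. Then
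\begin{equation}\label{e:rule}
\text{the particle at $m$ jumps if and only if}\quad \sum_{h\text{ empty}}\frac{\xi_h}{h-m}>0 .
\end{equation}
We prove that this has exactly the law \eqref{e:step}. All the sums in \eqref{e:rule} form one convolution, so in exact arithmetic a whole row costs one fast Fourier multiplication.

The law of the real zeros is due to Dixon \cite{Dix} and Anderson \cite{And}, and is familiar from minors of random matrices \cite{Bar,FR}. What we add is that rounding these zeros gives the discrete law with no error. This rests on the mean value property of $V$, which also underlies the walks of \cite{KOR}. Fast summation of Cauchy kernels goes back to \cite{GR}, and was applied to the zeros of such rational functions in \cite{GE}.

The Aztec diamond requires constant $\phi^\pm$, which corresponds to infinite $\fa$ and $\fb$. We compare the true walk with a tractable one through a multiplicative correction; a similar comparison appears in \cite{H}. We place $\fa$ and $\fb$ at distance of order $n^2$, and use the correction as an acceptance probability. We cannot afford $n^2$ variables $\xi_h$ in each row. We therefore reveal only their sums over blocks, and refine the blocks while some sign is in doubt. The cost is governed by the number of sums in \eqref{e:rule} that are close to zero, and the loop equation bounds this number.

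Section \ref{s:walk} describes the walks, and Section \ref{s:loop} derives two identities from the loop equation. In Section \ref{s:res} we prove the rule \eqref{e:rule} and estimate the probability of near ties. Section \ref{s:digits} collects the computational tools. The three theorems are proved in Sections \ref{s:loz}, \ref{s:dom} and \ref{s:glue}.

\paragraph{Notations}
We identify an increasing vector with the set of its entries. We write $|x|=\sum_ix_i$ and $V(x)=\prod_{i<j}(x_j-x_i)$, with empty products equal to one. We set $[u]=(q^u-1)/(q-1)$, and $[u]=u$ if $q=1$. This is an increasing function of $u$, and $[x]$ denotes the vector with entries $[x_i]$. The \emph{cost} of an algorithm is its number of bit operations. Constants in $O(\cdot)$ are absolute, except in Section \ref{s:glue}, where they depend on the number of trapezoids.

\section{Random Walk Representation}\label{s:walk}

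We use \eqref{e:step} with two choices of the drift:
\begin{itemize}
\item the \emph{trapezoid step}, with $\phi^+(z)=\fb-z$ and $\phi^-(z)=z-\fa$, where $\fa<\fb$ are integers and $x$ is a proper subset of $\{\fa,\dots,\fb\}$;
\item the \emph{constant step}, with $\phi^+=\alpha>0$ and $\phi^-=1$.
\end{itemize}
In both cases $a_e\geq0$. For the trapezoid step we denote the empty sites, or holes, by $h_1<\dots<h_k$, so that $k=\fb-\fa+1-N$. The holes perform one step of a Gelfand--Tsetlin pattern.

\begin{lemma}\label{l:dual}
For the trapezoid step, the map $e\mapsto y=\{\fa+1,\dots,\fb\}\setminus(x+e)$ is a bijection from $\{e:a_e>0\}$ to $\{y:y\prec h\}$. Particles to the left of $h_1$ jump, particles to the right of $h_k$ stay, and a particle $m\in(h_i,h_{i+1})$ jumps if and only if $m\geq y_i$. Moreover,
\[
a_e=(\fb-\fa)!\,\frac{V(y)}{V(h)} .
\]
\end{lemma}

\begin{proof}
We have $a_e>0$ exactly when a particle at $\fa$ jumps, a particle at $\fb$ stays, and no two particles collide. In a run of adjacent particles, those that jump must therefore form a terminal segment. This gives the bijection.

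Let $S=\{\fa,\dots,\fb\}$. The product of the distances from $x_i$ to the other points of $S$ is $(x_i-\fa)!(\fb-x_i)!$. Multiplying over $i$ gives $V(x)^2\prod_{i,j}|x_i-h_j|$. Since $V(S)=V(x)V(h)\prod_{i,j}|x_i-h_j|$, we obtain
\[
V(h)=\frac{V(S)V(x)}{\prod_i(x_i-\fa)!(\fb-x_i)!}.
\]
The same formula applies to $y$, $x+e$ and $S\setminus\{\fa\}$. We divide the two formulas and use $V(S)/V(S\setminus\{\fa\})=(\fb-\fa)!$.
\end{proof}

For dominoes we use the following standard encoding. In the language of partitions, vertical strips are added and horizontal strips are removed in turn.

\begin{proposition}[\cite{BCC,BK}]\label{p:aztec}
Domino tilings of the Aztec diamond of order $n$ are in bijection with sequences $x^n,\hat x^n,x^{n-1},\hat x^{n-1},\dots,x^1,\hat x^1$ of strictly increasing integer vectors, where $x^N$ and $\hat x^N$ have length $N$, and
\[
x^n=(0,1,\dots,n-1),\qquad \hat x^N-x^N\in\{0,1\}^N,\qquad \hat x^N_i\leq x^{N-1}_i<\hat x^N_{i+1}.
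\]
The number of vertical dominoes is $2\sum_N(|\hat x^N|-|x^N|)$. The dominoes are read off from consecutive rows in one pass.
\end{proposition}

All the entries in Proposition \ref{p:aztec} lie in $[0,n]$.

\section{Discrete Loop Equation}\label{s:loop}

The next lemma is the dynamical loop equation of \cite{H}, for the weights \eqref{e:step}. We include the short proof.

\begin{lemma}\label{l:loop}
Let $\phi^\pm$ be polynomials with $\sum_ea_e\neq0$, and let $A(z)=\sum_ea_e\prod_j(z-x_j-e_j)/\sum_ea_e$. Then
\begin{equation}\label{e:loop}
\frac{\phi^+(z)A(z+1)+\phi^-(z)A(z)}{\prod_j(z-x_j)}
\end{equation}
has no poles.
\end{lemma}

\begin{proof}
Fix $i$. Only vectors with $e_i=0$ contribute to $A(x_i+1)$, and only vectors with $e_i=1$ contribute to $A(x_i)$. Fix the $e_j$ with $j\neq i$, and let $\pi(z)=\prod_{j\neq i}(z-x_j-e_j)$. The two choices $e_i=0,1$ have weights $c\,\phi^-(x_i)\pi(x_i)$ and $c\,\phi^+(x_i)\pi(x_i+1)$, with the same $c$. In the numerator of \eqref{e:loop} at $z=x_i$, these weights are multiplied by $\phi^+(x_i)\pi(x_i+1)$ and $-\phi^-(x_i)\pi(x_i)$ respectively. The two terms cancel.
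\end{proof}

\begin{corollary}\label{c:loop}
For the constant step, $\sum_ea_e=(1+\alpha)^N$. For the trapezoid step,
\begin{equation}\label{e:mean}
\bE|e|=\frac Jk,\qquad J=\#\{(i,j):x_i<h_j\}.
\end{equation}
\end{corollary}

\begin{proof}
Let $s=|x|+\bE|e|$. Then $A(z)=z^N-sz^{N-1}+\cdots$, and
\[
A(z+1)-A(z)=Nz^{N-1}+\Big(\tbinom N2-(N-1)s\Big)z^{N-2}+\cdots .
\]
In both cases the numerator of \eqref{e:loop} has degree at most $N$, so \eqref{e:loop} is a constant.

For the constant step this constant is $1+\alpha$. Comparing coefficients of $z^{N-1}$ gives $\bE|e|=N\alpha/(1+\alpha)$. The left side equals $\alpha\partial_\alpha\log\sum_ea_e$, and $\sum_ea_e=1$ at $\alpha=0$. This proves the first claim.

For the trapezoid step the numerator is $(\fb-\fa)A(z)+(\fb-z)(A(z+1)-A(z))$, so the constant is $k-1$. The coefficients of $z^{N-1}$ give
\[
-ks+\fb N-\tbinom N2=-(k-1)|x|.
\]
Thus $k\,\bE|e|=\sum_i(\fb-x_i)-\binom N2=J$.
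\end{proof}

\section{Random Residues}\label{s:res}

In this section we realize the steps as functions of a random vector $w=(w_1,\dots,w_k)$, uniform on the simplex $\{w_j>0,\ \sum_jw_j=1\}$. We may write $w_j=\xi_j/\sum_l\xi_l$, with independent standard exponential variables $\xi_j$.

\subsection{The Sign Rule}

\begin{lemma}[\cite{Dix,And}]\label{l:DA}
Let $v_1<\dots<v_k$ be real, with $k\geq2$. On each interval $(v_i,v_{i+1})$, the function $R(z)=\sum_jw_j/(v_j-z)$ increases from $-\infty$ to $+\infty$. Its zeros $u_i\in(v_i,v_{i+1})$ have joint density $(k-1)!\,V(u)/V(v)$.
\end{lemma}

\begin{proof}
We have $R'>0$ and $-R(z)=\prod_i(z-u_i)/\prod_j(z-v_j)$. Taking residues gives
\[
w_j=\frac{\prod_i(v_j-u_i)}{\prod_{l\neq j}(v_j-v_l)} .
\]
Conversely, for any $u\in\prod_i(v_i,v_{i+1})$ these numbers are positive and sum to one. Hence $u\mapsto w$ is a bijection onto the simplex. Since $\partial w_j/\partial u_i=-w_j/(v_j-u_i)$, Cauchy's determinant gives
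\[
\Big|\det\Big(\frac{\partial w_j}{\partial u_i}\Big)_{i,j<k}\Big|
=\prod_{j<k}w_j\cdot\frac{V(u)V(v_1,\dots,v_{k-1})}{\prod_{i,j<k}|v_j-u_i|}=\frac{V(u)}{V(v)} .
\]
The vector $(w_1,\dots,w_{k-1})$ has constant density $(k-1)!$.
\end{proof}

For integers $h_1<\dots<h_k$ and an integer $m\notin h$, define
\begin{equation}\label{e:G}
G(m)=\sum_{j=1}^k\frac{w_j}{[h_j-m]} .
\end{equation}

\begin{proposition}\label{p:round}
Let $y_i$ be the least integer $m\in(h_i,h_{i+1})$ with $G(m)>0$, and let $y_i=h_{i+1}$ if there is none. Then $y$ has the law
\begin{equation}\label{e:Pq}
P_q(y\mid h)=c_{k,q}\,q^{|y|}\,\frac{V([y])}{V([h])},\qquad y\prec h .
\end{equation}
The constant $c_{k,q}$ does not depend on $h$, and $c_{k,1}=(k-1)!$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{l:DA} with $v_j=[h_j]$. Since $[h_j]-[m]=q^m[h_j-m]$, we have $R([m])=q^{-m}G(m)$. Hence, almost surely, $y_i=m$ if and only if $u_i\in([m-1],[m])$.

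We integrate $V(u)=\det(u_i^{\,j})$ over this box, one row at a time. The probability of a given $y\prec h$ is
\[
\frac{(k-1)!}{V([h])}\det\Big(\int_{[y_i-1]}^{[y_i]}u^j\,du\Big)_{1\leq i\leq k-1,\ 0\leq j\leq k-2}.
\]
Now $[m]-[m-1]=q^{m-1}$ and $[m-1]=q^{-1}([m]-1)$. Therefore
\[
\int_{[m-1]}^{[m]}u^j\,du=\frac{q^{m-1}}{j+1}\sum_{l=0}^j[m]^{j-l}[m-1]^l=q^{m-1}\pi_j([m]).
\]
Here $\pi_j$ is a polynomial of degree $j$, independent of $m$, with leading coefficient $(1+q^{-1}+\dots+q^{-j})/(j+1)$. By column operations, the determinant equals $q^{|y|-k+1}V([y])$ times the product of these leading coefficients. When $q=1$ they are all equal to one.
\end{proof}

\begin{theorem}\label{t:rule}
Let $q=1$, and let $h$ be the set of holes in the trapezoid step. Then $e_i=\mathbf 1\{G(x_i)>0\}$ has the law of that step. Equivalently, the rule \eqref{e:rule} is exact.
\end{theorem}

\begin{proof}
The function $G$ is positive to the left of $h_1$ and negative to the right of $h_k$. Between $h_i$ and $h_{i+1}$ it is increasing, so there $G(m)>0$ exactly when $m\geq y_i$. Thus $e$ corresponds to $y$ under the bijection of Lemma \ref{l:dual}. By Proposition \ref{p:round}, its probability is proportional to $V(y)$, and hence to $a_e$. Replacing $w$ by $\xi$ changes no sign.
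\end{proof}

\subsection{Near Ties}

To decide a sign from an approximation, we need $G(m)$ not to be too small. The first bound is crude, but it suffices when the cost is polynomial in the number of digits.

\begin{lemma}\label{l:crude}
Let $q\leq1$ and $h_k-h_1\leq W$. For an integer $m\in(h_1,h_k)\setminus h$ and $\varepsilon>0$, we have $\bP(|G(m)|\leq\varepsilon)\leq2\varepsilon W^2$.
\end{lemma}

\begin{proof}
We condition on $w_2,\dots,w_{k-1}$. Then $w_k$ is uniform on $[0,s]$, where $s=w_1+w_k$. Moreover, $G(m)$ is an affine function of $w_k$ with slope $1/[h_k-m]-1/[h_1-m]\geq1/W$. The probability is therefore at most $2\varepsilon W\,\bE[1/s]$. For $k\geq3$ the law of $s$ is $\mathrm{Beta}(2,k-2)$, and for $k=2$ we have $s=1$. In both cases $\bE[1/s]=k-1\leq W$.
\end{proof}

For the Aztec diamond the cost will grow like $1/\varepsilon$, and we need a bound with no polynomial loss. We obtain it by moving the boundary and reading the response from the loop equation.

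\begin{proposition}\label{p:ties}
Consider the trapezoid step, and let $K=\fb-\fa$. Suppose that $k\geq K/2$. Let $G^\xi(m)=\sum_j\xi_j/(h_j-m)$. For every $\varepsilon\geq1/K$,
\[
\sum_{i=1}^N\bP\big(|G^\xi(x_i)|\leq\varepsilon\big)\leq160N\varepsilon .
\]
\end{proposition}

\begin{proof}
We may assume that $\varepsilon\leq1/4$. Let $r=\lceil4\varepsilon K\rceil$, so that $r\leq K$ and $r\leq5\varepsilon K$. We move $\fb$ to $\fb+r$, and give the $r$ new holes fresh exponential variables, with sum $\Gamma$. This increases every $G^\xi(x_i)$ by at least $\Gamma/(2K)$.

The variable $\Gamma$ is independent of $G^\xi$, and $\bP(\Gamma>r/2)\geq1/8$ by the Paley--Zygmund inequality. On this event the increase exceeds $\varepsilon$. Then every particle with $-\varepsilon\leq G^\xi(x_i)\leq0$ stays in the old system and jumps in the new one. No particle ever changes in the opposite direction. Both systems are trapezoid steps by Theorem \ref{t:rule}, so \eqref{e:mean} gives
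\[
\frac18\sum_i\bP\big(-\varepsilon\leq G^\xi(x_i)\leq0\big)\leq\frac{J+Nr}{k+r}-\frac Jk\leq\frac{Nr}k\leq10N\varepsilon .
\]
Moving $\fa$ to $\fa-r$ treats the event $0<G^\xi(x_i)\leq\varepsilon$ in the same way. In that case the mean number of jumps decreases by $J/k-J/(k+r)$. This is at most $Nr/k$, because $J\leq Nk$.
\end{proof}

\section{Computing with Finitely Many Digits}\label{s:digits}

We realize $w$ as $w_j=S_j-S_{j-1}$. Here $S_0=0$, $S_k=1$, and $S_1<\dots<S_{k-1}$ are the order statistics of $k-1$ independent uniform variables on $[0,1]$.

We use two known facts about computation. A $\mathrm{Binomial}(M,1/2)$ variable can be sampled exactly at expected cost $(\log(M+2))^{O(1)}$ \cite{BKP}. Two integers of $M$ digits can be multiplied at cost $M(\log M)^{O(1)}$ \cite{SS}.

\begin{lemma}\label{l:lazy}
One can answer a sequence of queries for the first $p$ binary digits of $S_j$, with all answers referring to one exact sample. Conditionally on the past, each query has expected cost $(p+\log k)^{O(1)}$.
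\end{lemma}

\begin{proof}
Label each dyadic subinterval of $[0,1]$ by the number of uniform variables in it. Given the label $M$ of an interval, the label of its left half is $\mathrm{Binomial}(M,1/2)$, and these splittings are conditionally independent. We generate a splitting when it is first needed, and store it in a binary tree. To answer a query, we descend $p$ levels, at each level entering the half which contains the $j$-th smallest variable.
\end{proof}

The total weight of a block of consecutive indices is a difference of two of the $S_j$. Its approximation therefore takes two queries, however long the block is. Truncating the $S_j$ leaves the weights nonnegative, with sum one.

\begin{lemma}\label{l:sum}
Let $h_1,\dots,h_k$ be distinct integers in $[0,W]$. Let $w_j\geq0$ have sum one and $O(p+\log W)$ binary digits. The sum \eqref{e:G} can be computed with error at most $2^{-p}$
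\begin{enumerate}
\item for $q=1$, at any $k'$ integers of $[0,W]\setminus h$, at total cost $(k+k')(p+\log W)^{O(1)}$;
\item for rational $q\leq1$ of size at most $Q$, at all integers of $[0,W]\setminus h$, at total cost $W(p+\log(WQ))^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is the multipole method \cite{GR}. Take $L$ minimal with $2^L>W$, and consider the dyadic intervals $I$ of integers in $[0,2^L)$. Let $\#I$ be the size of $I$, and $c_I$ its midpoint. We call $I$ \emph{far} from $m$ if it is a singleton other than $\{m\}$, or if $m$ lies neither in $I$ nor in an adjacent dyadic interval of the same size. The maximal far intervals partition $[0,2^L)\setminus\{m\}$, and there are at most six of each size. If $I$ is far from $m$ and $h_j\in I$, then
\[
\frac1{h_j-m}=\frac1{c_I-m}\sum_{l\geq0}\Big(\frac{c_I-h_j}{\#I}\Big)^l\Big(\frac{\#I}{c_I-m}\Big)^l .
\]
The two ratios have absolute values at most $1/2$ and $1$. Keeping the terms with $l\leq p+2$ causes a total error of at most $2^{-p-2}$.

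We compute the moments $\sum_{h_j\in I}w_j((c_I-h_j)/\#I)^l$ for the at most $k(L+1)$ intervals that meet $h$. Each point $m$ then requires $O(Lp)$ operations. All the factors are bounded by one, so fixed point arithmetic with $O(p+L)$ digits suffices.

For the second part, $G$ is the convolution of the weights with the kernel $d\mapsto1/[-d]$, which we set to zero at $d=0$. For $1\leq d\leq W$ we have
\[
1\leq[d]\leq W,\qquad [d+1]=1+q[d],\qquad 1/[-d]=-q^d/[d].
\]
Thus the kernel is bounded by one. Since $q\leq1$, it is computed to $O(p+\log W)$ digits by $O(W)$ fixed point operations of comparable precision. We pack the weights into one integer, and the positive and negative parts of the kernel into two others, each with $O(W(p+\log W))$ digits. Two integer multiplications give the convolution.
\end{proof}

Since $|1/[d]|\leq1$ for $q\leq1$ and integers $d\neq0$, truncating the $S_j$ to $O(p+\log W)$ digits changes \eqref{e:G} by less than $2^{-p}$. Lemmas \ref{l:lazy} and \ref{l:sum} therefore evaluate the exact random function $G$ to any prescribed accuracy.

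\section{Sampler for Lozenge Tilings}\label{s:loz}

\begin{proposition}\label{p:gt}
Let $h\subset[0,W]$. The law $P_q(\cdot\mid h)$ can be sampled exactly at expected cost $k(\log W)^{O(1)}$ if $q=1$, and $W(\log(WQ))^{O(1)}$ if $q<1$ is rational of size at most $Q$.
\end{proposition}

\begin{proof}
We determine the vector $y$ of Proposition \ref{p:round} in rounds $p=1,2,\dots$, keeping the same $w$ throughout. In round $p$, values of $G$ are computed with error at most $2^{-p}$.

For $q<1$ we compute all the values. For $q=1$ we use that $G$ increases in each gap $(h_i,h_{i+1})$, and find $y_i$ by bisection. The bisections in all gaps run together, in $O(\log W)$ batches of at most $k-1$ evaluations. Round $p$ has conditional expected cost $k(p+\log W)^{O(1)}$ for $q=1$, and $W(p+\log(WQ))^{O(1)}$ for $q<1$.

If some computed value has absolute value at most $2^{-p}$, we abandon the round and start the next one. Otherwise all the signs we used are correct, and we output $y$. Round $p$ is abandoned only if $|G(m)|\leq2^{1-p}$ for some integer $m\in(h_1,h_k)\setminus h$. By Lemma \ref{l:crude}, this has probability at most $4W^32^{-p}$. The algorithm therefore stops almost surely, and summing over $p$ gives the stated cost.
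\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lozenge}]
Replacing each entry $m$ of $h^{k-t}$ by $W+t-m$ preserves the interlacing, and turns $q$ into $1/q$. We may therefore assume that $q\leq1$.

For $j=k,\dots,2$ we draw $h^{j-1}$ from $P_q(\cdot\mid h^j)$, with fresh random bits. All rows lie in $[0,W]$, so Proposition \ref{p:gt} gives the cost. By \eqref{e:Pq}, the probability of a pattern telescopes to
\begin{equation}\label{e:tele}
\frac{\prod_{j=2}^kc_{j,q}}{V([h])}\;q^{|h^1|+\dots+|h^{k-1}|},
\end{equation}
which is the required law.
\end{proof}

\section{Sampler for Domino Tilings}\label{s:dom}

In this section $q=1$, and $x$ is a nonempty subset of $\{0,\dots,W\}$, with $W\geq2$.

\subsection{Distant Boundaries}

We first show that the trapezoid step can be sampled without visiting most of its holes.

\begin{proposition}\label{p:far}
Suppose that $\fa<0$, $\fb>W$ and $K=\fb-\fa\geq2W$. Then the trapezoid step can be sampled exactly at expected cost $W(\log K)^{O(1)}$.
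\end{proposition}

\begin{proof}
We have $N\leq W+1$ and $K/2\leq k\leq K$. By Theorem \ref{t:rule}, it suffices to find the signs of the $G(x_i)$. We proceed in rounds $\ell=1,2,\dots$, keeping the same $w$.

\emph{The algorithm.} In round $\ell$ we divide the holes into blocks. Holes in $[0,W]$ are singletons. On each side of $[0,W]$, the holes whose distance from $[0,W]$ lies in $[2^s,2^{s+1})$ are divided into runs of $\max(1,2^{s-\ell})$ consecutive sites. The last run is cut off at $\fa$ or $\fb$. The number of blocks is $O(W+\min(2^\ell,K)\log K)$, and all of them are singletons once $2^\ell>K$.

For a block $I$, let $w(I)$ be its total weight, $h_I$ its leftmost point, and $d(I)$ its distance from $[0,W]$. Define
\[
G_\ell(m)=\sum_I\frac{w(I)}{h_I-m},\qquad \rho_\ell=\sum_{I:\,\#I>1}\frac{w(I)}{d(I)} .
\]
Every block has diameter at most $2^{-\ell}d(I)$. Hence $|G(x_i)-G_\ell(x_i)|\leq2^{-\ell}\rho_\ell$.

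Let $\eta_\ell=2^{-\ell}K^{-2}$. By Lemmas \ref{l:lazy} and \ref{l:sum}, we can compute approximations $\tilde G_\ell(x_i)$ and $\tilde\rho_\ell$, with errors at most $\eta_\ell$, at conditional expected cost
\begin{equation}\label{e:cost}
(W+\min(2^\ell,K))(\ell+\log K)^{O(1)} .
\end{equation}
Then $|G(x_i)-\tilde G_\ell(x_i)|\leq2^{-\ell}\tilde\rho_\ell+2\eta_\ell$. If every $|\tilde G_\ell(x_i)|$ exceeds the right side, the signs are correct and we stop. Otherwise we start the next round.

\emph{The probability of continuing.} If round $\ell$ does not stop, then
\begin{equation}\label{e:fail}
\min_i|G(x_i)|\leq2^{1-\ell}\rho_\ell+6\eta_\ell .
\end{equation}
We claim that \eqref{e:fail} has probability $O(W2^{-\ell}\log^2K)$.

If $2^\ell>K$, then $\rho_\ell=0$. Lemma \ref{l:crude}, with $K$ in place of $W$, bounds the probability by $12N2^{-\ell}$.

If $2^\ell\leq K$, write $w_j=\xi_j/\Xi$, where $\Xi=\sum_j\xi_j$. Outside an event of probability at most $1/K\leq2^{-\ell}$, all the $\xi_j$ are at most $2\log K$. Each site of a block $I$ outside $[0,W]$ is at distance less than $2d(I)$ from $[0,W]$. Therefore
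\[
\Xi\rho_\ell\leq2\log K\cdot4\sum_{d=1}^K\frac1d=O(\log^2K),\qquad \Xi\eta_\ell\leq2^{1-\ell}.
\]
Multiplying \eqref{e:fail} by $\Xi$ gives $\min_i|G^\xi(x_i)|\leq C2^{-\ell}\log^2K$ for an absolute constant $C\geq1$. This threshold is at least $1/K$, so Proposition \ref{p:ties} proves the claim.

\emph{The total cost.} By \eqref{e:cost}, the expected cost after the first round is at most
\[
\sum_{\ell\geq1}\min\big(1,O(W2^{-\ell}\log^2K)\big)\,\big(W+\min(2^{\ell+1},K)\big)\,(\ell+\log K)^{O(1)} .
\]
Each term with $2^\ell\leq K$ is at most $W(\log K)^{O(1)}$. Each remaining term is at most $W\cdot K2^{-\ell}(\ell+\log K)^{O(1)}$, and these also sum to $W(\log K)^{O(1)}$.
\end{proof}

\subsection{The Correction Factor}

\begin{proposition}\label{p:const}
For rational $\alpha$ of size at most $Q$, the constant step can be sampled exactly at expected cost $W(\log(WQ))^{O(1)}$.
\end{proposition}

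\begin{proof}
Write $\alpha=r/s$ with integers $1\leq r,s\leq Q$. Let $L=4W(W+1)$, $\fa=-sL$ and $\fb=rL$. We draw $e$ from the trapezoid step by Proposition \ref{p:far}. We accept it with probability $\prod_i\theta_i^{1-e_i}$, where
\[
\theta_i=\frac{\fb-x_i}{\alpha(x_i-\fa)}=\frac{1-x_i/(rL)}{1+x_i/(sL)}\in\Big[1-\frac{2W}L,\,1\Big].
\]
If $e$ is rejected, we start again with fresh random bits. The probability of drawing and accepting $e$ is proportional to
\[
\frac{V(x+e)}{V(x)}\prod_i(\fb-x_i)^{e_i}\big(\theta_i(x_i-\fa)\big)^{1-e_i}
=\frac{V(x+e)}{V(x)}\,\alpha^{|e|}\prod_i\frac{\fb-x_i}{\alpha}.
\]
The last product does not depend on $e$, so the accepted vector has the law of the constant step.

Each attempt is accepted with probability at least $1-2NW/L\geq1/2$. The acceptance test consists of at most $N$ independent coins with rational biases $\theta_i$. Each coin is simulated by comparing fair bits with the binary digits of $\theta_i$, at expected cost $(\log(WQ))^{O(1)}$.
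\end{proof}

\begin{proof}[Proof of Theorem \ref{t:domino}]
We generate the sequence of Proposition \ref{p:aztec}. For $N=n,\dots,1$, we obtain $\hat x^N$ from $x^N$ by a constant step. If $N\geq2$, we then draw $y$ from $P_1(\cdot\mid\hat x^N)$ and set $x^{N-1}_i=y_i-1$. By Propositions \ref{p:gt} and \ref{p:const} with $W=n$, the expected cost is $n^2(\log(nQ))^{O(1)}$.

By Corollary \ref{c:loop} and \eqref{e:Pq}, the probability of a given sequence is
\[
\prod_{N=1}^n\frac{\alpha^{|\hat x^N|-|x^N|}\,V(\hat x^N)}{(1+\alpha)^N\,V(x^N)}\cdot\frac{(N-1)!\,V(x^{N-1})}{V(\hat x^N)}
=\frac{\alpha^{\sum_N(|\hat x^N|-|x^N|)}}{(1+\alpha)^{n(n+1)/2}} .
\]
Here $x^0$ is empty, and we used $V(x^n)=\prod_{j<n}j!$. This is the required law.
\end{proof}

\section{Gluings of Trapezoids}\label{s:glue}

A \emph{gluing} is specified by two families of integer intervals in $[0,n]$, namely $I_1,\dots,I_r$ and $I'_1,\dots,I'_{r'}$. The intervals in each family are disjoint and listed from left to right. They are the bases of the trapezoids on the two sides of a line. We are also given a set $\Lambda$, contained in the union of each family, where lozenges may cross the line. Each interval carries a prescribed set of dents outside $\Lambda$, and a prescribed number of further dents, denoted by $n_j$ or $n'_j$.

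A tiling consists of a set $X\subset\Lambda$ with $\#(X\cap I_j)=n_j$ and $\#(X\cap I'_j)=n'_j$, together with one Gelfand--Tsetlin pattern for each interval. The top row of this pattern is formed by the points of $X$ in the interval and the prescribed dents. We assume that a tiling exists, and write $N=\sum_jn_j=\sum_jn_j'$.

Given $X$, the patterns are independent and uniform, and Theorem \ref{t:lozenge} samples them. It remains to sample $X$. We combine the sequential sampling of a determinantal process \cite{Wil97,Pou} with the Christoffel--Darboux structure of its kernel \cite{DK}. We use the following result of Gohberg, Kailath and Olshevsky \cite{GKO}. Suppose that $\mathsf H$ is an invertible $N\times N$ matrix, and that $\mathsf S,\mathsf T$ are diagonal matrices with no diagonal entry in common. If $\mathsf T\mathsf H-\mathsf H\mathsf S$ is given as a sum of boundedly many rank one matrices, then a linear system with matrix $\mathsf H$ can be solved with $O(N^2)$ arithmetic operations. The same then holds for $\mathsf H^\top$.

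\begin{proof}[Proof of Theorem \ref{t:glue}]
We may assume that $N\geq1$. We discard the intervals with $n_j=0$ or $n_j'=0$, and remove their sites from $\Lambda$. By \eqref{e:tele}, the number of patterns with top row $h$ is $V(h)/\prod_{j<k}j!$. Hence, on sets with the prescribed cardinalities, the law of $X$ is proportional to
\begin{equation}\label{e:row}
\prod_jV(X\cap I_j)\prod_jV(X\cap I_j')\prod_{m\in X}\mu(m).
\end{equation}
Here $\mu(m)>0$ is the product of the distances from $m$ to the prescribed dents of the two intervals containing $m$.

Choose distinct half-integers $s_1,\dots,s_N,t_1,\dots,t_N$. We assign $n_j$ of the $s_a$ to $I_j$, and let $\Pi_j$ be the monic polynomial with these roots. We define $\Pi_j'$ from the $t_a$ in the same way. Let $\mathsf F$ and $\mathsf F'$ be the $\Lambda\times N$ matrices with columns
\[
\mathbf 1_{I_j}(m)\frac{\Pi_j(m)}{m-s_a},\qquad \mu(m)\mathbf 1_{I'_j}(m)\frac{\Pi'_j(m)}{m-t_a},
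\]
where $j$ is the interval to which the root is assigned. These matrices are computed with $O(n^2)$ operations.

The polynomials $\Pi_j(m)/(m-s_a)$ form a basis of the polynomials of degree less than $n_j$. Thus \eqref{e:row} is a constant multiple of $\det\mathsf F_X\det\mathsf F'_X$, and this product vanishes for sets of size $N$ with the wrong cardinalities. By the Cauchy--Binet formula, $\mathsf H=\mathsf F'^\top\mathsf F$ is invertible, and $X$ is determinantal with kernel $\mathsf K=\mathsf F\mathsf H^{-1}\mathsf F'^\top$.

Let $\mathsf M$, $\mathsf S$ and $\mathsf T$ be the diagonal matrices with entries $m\in\Lambda$, $s_a$ and $t_a$. Then
\[
\mathsf M\mathsf F=\mathsf F\mathsf S+\mathsf U\mathsf E,\qquad \mathsf M\mathsf F'=\mathsf F'\mathsf T+\mathsf U'\mathsf E' .
\]
The columns of $\mathsf U$ and $\mathsf U'$ are $\mathbf 1_{I_j}\Pi_j$ and $\mu\mathbf 1_{I_j'}\Pi_j'$, and the zero-one matrices $\mathsf E,\mathsf E'$ record the assignments. It follows that $\mathsf T\mathsf H-\mathsf H\mathsf S=\mathsf F'^\top\mathsf U\mathsf E-\mathsf E'^\top\mathsf U'^\top\mathsf F$, so \cite{GKO} applies.

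Since $(1-\mathsf K)\mathsf F=0$ and $\mathsf F'^\top(1-\mathsf K)=0$, we have
\begin{align*}
\mathsf M\mathsf K-\mathsf K\mathsf M&=(1-\mathsf K)\mathsf M\mathsf K-\mathsf K\mathsf M(1-\mathsf K)\\
&=(1-\mathsf K)\mathsf U\cdot\mathsf E\mathsf H^{-1}\mathsf F'^\top-\mathsf F\mathsf H^{-1}\mathsf E'^\top\cdot\mathsf U'^\top(1-\mathsf K).
\end{align*}
With $O(n^2)$ operations we thus find vectors $A(m),B(m)$ of length $r+r'$ such that
\begin{equation}\label{e:int}
(m-m')\,\mathsf K(m,m')=A(m)\cdot B(m')\qquad\text{for all }m,m'\in\Lambda .
\end{equation}
This determines $\mathsf K$ off the diagonal. The constant function lies in the range of $\mathsf F$, so the rows of $\mathsf K$ sum to one. This gives the diagonal with $O(n^2)$ more operations.

We now decide the sites one at a time. A site $m_0$ belongs to $X$ with probability $\mathsf K(m_0,m_0)$. Let $\gamma=\mathsf K(m_0,m_0)$ if it is included, and $\gamma=\mathsf K(m_0,m_0)-1$ otherwise. Almost surely $\gamma\neq0$. The conditional process on the remaining sites is determinantal, with kernel
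\[
\mathsf K(m,m')-\gamma^{-1}\mathsf K(m,m_0)\mathsf K(m_0,m').
\]
Because $A(m_0)\cdot B(m_0)=0$, this kernel satisfies \eqref{e:int} with the vectors
\[
A(m)-\gamma^{-1}\mathsf K(m,m_0)A(m_0),\qquad B(m')-\gamma^{-1}\mathsf K(m_0,m')B(m_0).
\]
We store only these vectors and the diagonal. Each site then takes $O(n)$ operations and one comparison with a uniform variable. This samples $X$, and completes the proof.
\end{proof}

\end{document}
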